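\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\An}{\mathbb A}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ft}{\mathfrak t}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Rot}{\mathrm{Rot}}
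\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\lvir}{\ell_{\mathrm{vir}}}

\title[Solvable groups of analytic surface diffeomorphisms]
{On the virtual derived length of solvable groups of real analytic surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a closed real analytic surface and $G$ a solvable group of analytic diffeomorphisms of $S$. We prove that $G$ has a finite index subgroup of derived length at most $4$, and that this value is attained on every $S$. More precisely, the bound is $4-d(G)$, where $d(G)$ is the least dimension of a compact $G$-invariant analytic submanifold. We do not assume that $G$ is finitely generated, has a finite orbit or preserves an area form. It follows that Thompson's group $F$ has no faithful analytic action on a closed surface.
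\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected real analytic manifold and let $\Diff^\omega(M)$ be its group of analytic diffeomorphisms. By the Lie--Kolchin theorem, a solvable subgroup of $\GL_n(\C)$ has a triangularizable subgroup of finite index, whose derived length is bounded in terms of $n$. Smooth diffeomorphism groups have no such property: maps with nested supports generate iterated wreath products of any length. Analytic continuation rules out this construction, and one expects $\Diff^\omega(M)$ to behave like a linear group in this respect. We prove that it does when $M$ is a surface, and we find the exact bound.

\subsection{Solvable groups of analytic diffeomorphisms}

Write $G'=G^{(1)}$, $G''=G^{(2)},\dots$ for the derived series of a group $G$, and $\ell(G)$ for its derived length. The \emph{virtual derived length} $\lvir(G)$ is the least derived length of a finite index subgroup of $G$.

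\begin{question}\label{q:main}
Is $\lvir(G)$ bounded in terms of $\dim M$ when $G$ ranges over the solvable subgroups of $\Diff^\omega(M)$?
\end{question}

The subject goes back to Ghys \cite{Gh}. He proved that solvable groups of orientation preserving analytic diffeomorphisms of the circle are metabelian, and that so are \emph{nilpotent} groups of analytic diffeomorphisms of the sphere. Rebelo \cite{Re} treated nilpotent groups on the torus. Franks and Handel \cite{FH} showed that solvable groups of \emph{area preserving} analytic diffeomorphisms are virtually abelian in genus zero. The local theory was developed by Martelo and Rib\'on \cite{MR} and by Rib\'on \cite{Ri}, as part of a program to describe solvable groups of analytic diffeomorphisms of manifolds. It answers Question~\ref{q:main} in the presence of a finite orbit.

\begin{theorem}[{\cite{MR}}]\label{t:MR}
A solvable group of formal diffeomorphisms of $(\C^n,0)$ whose linear part has connected Zariski closure has derived length at most $2n$. In particular, if a solvable subgroup $G\le\Diff^\omega(M)$ has a finite orbit, then $\lvir(G)\le 2\dim M$.
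\end{theorem}

Solvable groups need not have finite orbits, even when $\chi(M)\neq0$: the Euclidean motions of the plane have none on $\RP^2$. On the torus, the maps $(x,y)\mapsto(x+b,y+f(x))$, with $b$ a constant and $f$ a periodic analytic function, form a solvable group whose last nontrivial derived subgroup has no finite orbit either. To our knowledge, Question~\ref{q:main} was open in dimension two.

\subsection{Virtual derived length and invariant submanifolds}

Let $S$ be a closed connected real analytic surface. For $G\le\Diff^\omega(S)$, let $d(G)$ be the least dimension of a nonempty compact $G$-invariant analytic submanifold of $S$, possibly disconnected. So $d(G)=0$ when $G$ has a finite orbit, $d(G)=1$ when it has none but preserves a finite disjoint union of analytic circles, and $d(G)=2$ otherwise.

\begin{theorem}\label{t:main}
For every solvable subgroup $G\le\Diff^\omega(S)$, we have
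$$\lvir(G)\le 4-d(G).$$
Moreover, if $d(G)=2$, then $S$ is a torus or a Klein bottle.
\end{theorem}

The case $d(G)=0$ is contained in Theorem~\ref{t:MR}. With the other two cases we obtain the answer to Question~\ref{q:main} for surfaces.

\begin{corollary}\label{c:four}
Every solvable subgroup $G\le\Diff^\omega(S)$ satisfies $\lvir(G)\le4$. If equality holds, then $G$ has a finite orbit.
\end{corollary}

Put $W_1=\Z$ and $W_{n+1}=W_n\wr\Z$. These groups act faithfully and smoothly on every surface. Thompson's groups $F$ and $T$ act faithfully and smoothly on the circle \cite{GS}, hence on the torus.

\begin{corollary}\label{c:thompson}
The group $W_5$ does not embed in $\Diff^\omega(S)$. Every homomorphism $F\to\Diff^\omega(S)$ has abelian image, and every homomorphism $T\to\Diff^\omega(S)$ is trivial.
\end{corollary}

When $\chi(S)\ne0$ we follow the strategy of Ghys: we find an invariant analytic set, here by the fixed point theorems of Franks, Handel and Parwani, and we study Taylor expansions along it. The main difficulty is the torus, where there may be no such set. There we use rotation theory to show that the whole group has uniformly bounded deviations in one rational direction. This yields invariant continua for $G'$, which a priori are not even locally connected. We then prove that if $G$ is not virtually metabelian, one of these continua meets exactly one circle from a family of analytic circles of fixed points. That circle is therefore invariant under $G'$, which leads to a contradiction.

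\subsection{Optimality}

All three bounds of Theorem~\ref{t:main} are sharp.

\begin{theorem}\label{t:opt}
\begin{enumerate}
\item For every $S$, there is a solvable subgroup $G\le\Diff^\omega(S)$ with four generators such that $\lvir(G)=4$.
\item For each $d\in\{0,1,2\}$, there is a solvable subgroup $G\le\Diff^\omega(\T^2)$ with $d(G)=d$ and $\lvir(G)=4-d$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not settle Question~\ref{q:main} in dimension three or more. Also, our proof does not control the index of the subgroup in Corollary~\ref{c:four}, so it does not bound $\ell(G)$ itself.
\end{remark}

\subsection{Terminology and notation}

An \emph{analytic set} in $S$ is the common zero set of a family of analytic functions on $S$. A \emph{circle} is a compact connected analytic submanifold of dimension one. Two distinct circles meet in a finite set. Since $S$ embeds analytically in some $\R^N$ \cite{Gr}, the common fixed set $\Fix(A)$ of any $A\subset\Diff^\omega(S)$ is analytic. For oriented $S$, we write $\Diff^\omega_+(S)$ for the orientation preserving subgroup. For an abelian group $A$, we put $A^k=\{a^k:a\in A\}$.

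Solvable groups are amenable, so their actions by homeomorphisms on compact metric spaces have invariant probability measures.

\section{Preliminary results}

\subsection{Invariant analytic sets}

An analytic set $Y\neq S$ is defined by finitely many equations, and it is a finite graph \cite{WB}. In particular it has finitely many components, and it is a one-dimensional analytic submanifold near all but finitely many of its points.

\begin{lemma}\label{l:analytic}
Let $G\le\Diff^\omega(S)$.
\begin{enumerate}
\item If $G$ preserves an analytic set $Y\ne\emptyset,S$, then $d(G)\le1$. If in addition $G$ has no finite orbit, then $Y$ is a finite disjoint union of circles.
\item If $H\le G$ has finite index, then $d(H)=d(G)$.
\item If $d(G)=2$, then a nontrivial torsion free abelian normal subgroup $A$ of $G$ has no finite orbit.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The points near which $Y$ is not a one-dimensional analytic submanifold form a finite invariant set. If this set is empty, $Y$ is a finite disjoint union of circles.

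(2) Clearly $d(H)\le d(G)$, and $H$ has a finite orbit if and only if $G$ does. Suppose that $d(H)=1$. Then $G$ permutes a finite nonempty family of circles. The points lying on two of them form a finite invariant set, which must be empty. So $d(G)=1$.

(3) If $A$ had an orbit with $k$ points, then $\Fix(A^{k!})$ would be a $G$-invariant analytic set different from $\emptyset$ and $S$.
\end{proof}

The next lemma is standard.

\begin{lemma}\label{l:circle}
A solvable group of orientation preserving analytic diffeomorphisms of a circle without finite orbit is abelian.
\end{lemma}

\begin{proof}
Let $\nu$ be an invariant probability measure. Its support is infinite. The rotation number $h\mapsto\nu([x,hx))\bmod 1$ is a homomorphism. An element of its kernel has a fixed point, so it fixes the support of $\nu$ pointwise. Being analytic, it is the identity.
\end{proof}

\subsection{Fixed points of abelian groups}

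\begin{theorem}[{\cite{FHP1,FHP2}}]\label{t:FHP}
Let $A$ be an abelian group of orientation preserving $C^1$ diffeomorphisms of an oriented surface $\Sigma$.
\begin{enumerate}
\item If $\Sigma=\R^2$, and $A$ is finitely generated and preserves a nonempty compact set, then $\Fix(A)\ne\emptyset$.
\item If $\Sigma$ is the sphere, then a subgroup of index at most two in $A$ has a fixed point.
\item If $\Sigma$ is closed of genus at least two and all elements of $A$ are isotopic to the identity, then $\Fix(A)\ne\emptyset$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{p:chi}
Suppose that $S$ is oriented and $\chi(S)\ne0$. Then $d(G)\le1$ for every solvable subgroup $G\le\Diff_+^\omega(S)$.
\end{proposition}

\begin{proof}
We may assume that $G$ is infinite. We use Lemma~\ref{l:analytic}(1) and (2) throughout.

Suppose that $S$ is the sphere, and let $A$ be the last nontrivial derived subgroup of $G$. A subgroup $A_1\le A$ of index at most two fixes a point $p$. If $A^2\ne1$, then $\Fix(A^2)$ is a nonempty proper invariant analytic set. If $A^2=1$, the differential at $p$ embeds $A_1$ in $\{\pm\Id\}$, so $A$ is finite. The centralizer of an element $a\neq 1$ of $A$ then has finite index in $G$. It preserves $\Fix(a)$, which is nonempty by the Lefschetz theorem.

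Suppose that $S$ has genus at least two, and let $G_0$ be the kernel of the map from $G$ to the mapping class group. If $G_0\ne1$, apply Theorem~\ref{t:FHP}(3) to its last nontrivial derived subgroup, which is normal in $G$. If $G_0=1$, then $G$ has a finitely generated abelian subgroup $B$ of finite index, as does every solvable subgroup of a mapping class group \cite{BLM}. Take $b\in B$ of infinite order. Since $\chi(S)\ne0$, some power $b^k$ with $k\geq1$ has a fixed point \cite{Fu}, and $B$ preserves $\Fix(b^k)$.
\end{proof}

\subsection{Rotation sets}

Let $\T^2=\R^2/\Z^2$, with coordinates $(x,y)$ on $\R^2$. Let $f$ be a homeomorphism of $\T^2$ isotopic to the identity and $\tilde f$ a lift to $\R^2$. For an $f$-invariant probability measure $\mu$, put
$$\rho_\mu(\tilde f)=\int_{\T^2}(\tilde f-\Id)\,d\mu\in\R^2 .$$
The \emph{rotation set} $\Rot(\tilde f)$ is the compact convex set of all these vectors \cite{MZ}. If $\tilde g$ lifts a homeomorphism $g$ that acts on homology by the matrix $g_*$, then $\tilde g-g_*$ is periodic. Hence
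\begin{equation}\label{e:conj}
\rho_{g\mu}(\tilde g\tilde f\tilde g^{-1})=g_*\rho_\mu(\tilde f),\qquad
\Rot(\tilde g\tilde f\tilde g^{-1})=g_*\Rot(\tilde f).
\end{equation}

\begin{theorem}\label{t:rot}
\begin{enumerate}
\item \textup{(Franks \cite{Fr1,Fr2})} If $\Rot(\tilde f)$ has a rational extreme point or nonempty interior, then $f$ has a periodic point.
\item \textup{(Le Calvez--Tal \cite[Theorem C]{LT})} The boundary of $\Rot(\tilde f)$ contains no segment of irrational slope with a rational point in its relative interior.
\item \textup{(D\'avalos \cite[Theorem B]{Da})} If $\Rot(\tilde f)$ is a nondegenerate segment in $\R\times\{0\}$, then $|y(\tilde f^nz)-y(z)|$ is bounded independently of $z\in\R^2$ and $n\in\Z$.
\end{enumerate}
\end{theorem}

\subsection{Essential continua in the annulus}

Let $\An=\R/\Z\times\R$ and $\sigma(x,y)=(x,y+1)$, so that $\T^2=\An/\langle\sigma\rangle$. Call a homeomorphism $h$ of $\An$ \emph{admissible} if it preserves the orientation and commutes with $\sigma$. Such an $h$ preserves both ends of $\An$, and its vertical displacement
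$$\delta_h=y\circ h-y$$
descends to a continuous function on $\T^2$. The \emph{oscillation} of $\delta_h$ is $\max\delta_h-\min\delta_h$.

An \emph{essential continuum} is a compact connected set $X\subset\An$ separating the two ends. We write $U^+(X)$ and $U^-(X)$ for the components of $\An\setminus X$ at the upper and lower end. The \emph{height} of $X$ is the length of the interval $y(X)$. A \emph{circloid} is a minimal element, for inclusion, among the essential continua $X$ with $\An\setminus X=U^+(X)\cup U^-(X)$.

Let $\Omega\subset\An$ be a connected open neighborhood of the lower end on which $y$ is bounded above. Let $V^+$ be the upper unbounded component of $\An\setminus\overline\Omega$, and $V^-$ the lower unbounded component of $\An\setminus\overline{V^+}$. Then $\Omega\subset V^-$, so $V^+$ is also the upper unbounded component of $\An\setminus\overline{V^-}$. By J\"ager's construction \cite[Lemma 3.2]{Ja},
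$$\Lambda(\Omega):=\An\setminus(V^+\cup V^-)$$
is a circloid. It is invariant under every admissible homeomorphism that preserves $\Omega$. It follows from the definition that, for every essential simple closed curve $E$,
\begin{equation}\label{e:Lambda}
\Lambda(\Omega)\cap\Omega=\emptyset,\qquad\text{and}\qquad
\Omega\subset U^-(E)\ \Longrightarrow\ \Lambda(\Omega)\cap U^+(E)=\emptyset .
\end{equation}
A group of admissible homeomorphisms with uniformly bounded vertical displacements preserves a circloid: take for $\Omega$ the union of the images of $\{y<0\}$.

\begin{theorem}[{Koropecki \cite[Theorem B]{Ko}}]\label{t:Ko}
Let $h$ be admissible, $\Lambda$ an $h$-invariant circloid and $\nu$ an $h$-invariant probability measure on $\Lambda$. If some lift $\tilde h$ of $h$ to $\R^2$ satisfies $\int(x\circ\tilde h-x)\,d\nu=0$, then $h$ has a fixed point in $\Lambda$.
\end{theorem}

In \cite{Ko} the ambient annulus is compact. This makes no difference, because by the Schoenflies theorem $h$ agrees near $\Lambda$ with a compactly supported homeomorphism of $\An$.

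The next two lemmas let us pass from one homeomorphism to a whole group.

\begin{lemma}\label{l:osc}
Let $\cH$ be a set of admissible homeomorphisms and $X$ an essential continuum. If the continua $hX$, for $h\in\cH$, have bounded heights, then the functions $\delta_h$ have bounded oscillations.
\end{lemma}

\begin{proof}
Let $r$ bound the heights. Choose $n\geq1$ such that the band $\{0\le y\le1\}$ lies in $U^+(\sigma^{-n}X)\cap U^-(\sigma^nX)$. If $y(hX)\subset[c,c+r]$, then $h$ maps this band into
$$U^+(\sigma^{-n}hX)\cap U^-(\sigma^nhX)\subset\{c-n\le y\le c+r+n\}.$$
So $\delta_h$ has oscillation at most $r+2n+1$.
\end{proof}

\begin{lemma}\label{l:height}
Let $a$ be an admissible homeomorphism without periodic points. Let $\cH$ be a set of admissible homeomorphisms and $X$ an essential continuum such that $hX$ is $a$-invariant for every $h\in\cH$. Then the continua $hX$ have bounded heights.
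\end{lemma}

\begin{proof}
Let $m$ be an integer larger than the height of $X$. Every image $Y$ of $X$ under an admissible homeomorphism satisfies
\begin{equation}\label{e:thin}
\sigma^mY\subset U^+(Y),\qquad \sigma^{-m}Y\subset U^-(Y).
\end{equation}
Fix $h_0\in\cH$, and suppose that the heights are unbounded. A continuum of large height meets many consecutive translates of $h_0X$. So there are $Y=hX$ with $h\in\cH$, and $Y_0=\sigma^kh_0X$ with $k\in\Z$, such that $Y$ meets both $Y_0$ and $\sigma^{2m}Y_0$.

The set $Z=\sigma^m(Y\cup Y_0)$ is then an $a$-invariant continuum. The nonempty compact invariant set $Y\cap\sigma^{2m}Y_0$ contains a recurrent point $z$ of $a$. By \eqref{e:thin},
$$z\in U^-(\sigma^mY)\cap U^+(\sigma^mY_0).$$
Thus $z\notin Z$, and the component $V$ of $\An\setminus Z$ containing $z$ is bounded. It is therefore a complementary component of a continuum in the sphere $\An\cup\{\pm\infty\}$, so it is an open disc.

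As $z$ is recurrent, there is a least $n\geq1$ with $a^nV=V$, and $z$ is recurrent for $a^n|_V$. By Brouwer's lemma, an orientation preserving homeomorphism of the plane with a recurrent point has a fixed point. So $a$ has a periodic point, a contradiction.
\end{proof}

\section{Upper bounds of virtual derived lengths}

\subsection{Formal neighborhoods of points and circles}

\begin{proposition}\label{p:formal}
Let $S$ be oriented and let $G\le\Diff^\omega_+(S)$ be solvable.
\begin{enumerate}
\item[(I)] If $G$ fixes a point $p$, then $\lvir(G)\le4$.
\item[(II)] If $G$ preserves a circle $C$ and has no finite orbit on it, then $\lvir(G)\le3$.
\end{enumerate}
\end{proposition}

Part (I) is a case of Theorem~\ref{t:MR}. We prove it together with (II), at no extra cost. The use of infinitesimal generators, and the division into cases by the rank of an abelian algebra of vector fields, follow \cite{ET,Gh,MR}.

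In case (I), take coordinates at $p$ and put $R=\R[[x,y]]$ and $I=(x,y)$. In case (II), take analytic tubular coordinates $(x,y)\in\R/\Z\times(-1,1)$ with $C=\{y=0\}$, and put $R=C^\omega(C)[[y]]$ and $I=(y)$. Let $K$ be the fraction field of $R$. Its elements killed by both $\partial_x$ and $\partial_y$ are the real constants. The group $G$ acts on $R$ by $g\cdot f=f\circ g^{-1}$, and this action is faithful by analyticity. It also acts on vector fields and forms with coefficients in $K$.

Call $g\in G$ \emph{unipotent} if $Dg(p)$ is unipotent in case (I), and if
$$g(x,y)=(x+O(y),\,y+O(y^2))$$
in case (II). After passing to a finite index subgroup of $G$, the unipotent elements form a normal subgroup $U$, and the following holds.
\begin{itemize}
\item In case (I), $G'\subset U$. This follows from the Lie--Kolchin theorem.
\item In case (II), $G$ preserves the orientation of $C$. By Lemma~\ref{l:circle}, every $g\in G'$ has the form $(x+O(y),\lambda_g(x)y+O(y^2))$ with $\lambda_g>0$. As $g\mapsto\lambda_g$ is a homomorphism, $G''\subset U$.
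\end{itemize}

On each $R/I^k$, the group $U$ preserves a finite flag of subspaces and acts trivially on the successive quotients. So for $u\in U$ the series
$$\log u=\sum_{n\ge1}(-1)^{n-1}(u-1)^n/n$$
converges $I$-adically to a vector field with coefficients in $R$. In case (II) it has the form $O(y)\partial_x+O(y^2)\partial_y$. We use the following properties.
\begin{enumerate}
\item[(L1)] The map $\log$ is injective and $\log(gug^{-1})=g\cdot\log u$. Two elements of $U$ commute if and only if their logarithms commute.
\item[(L2)] The field $\log(uv)-\log u-\log v$ is a limit of real linear combinations of iterated brackets of $\log u$ and $\log v$.
\item[(L3)] If $\xi$ is a vector field with coefficients in $R$, then $[\log u,\xi]$ is a limit of real linear combinations of the fields $u^n\cdot\xi$.
\item[(L4)] A function, vector field or $1$-form $\theta$ with coefficients in $K$ is fixed by $u$ if and only if it is killed by the Lie derivative $\cL$ along $\log u$.
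\end{enumerate}
Here (L2) is the Baker--Campbell--Hausdorff formula. On tensors with coefficients in $R$, the operators $u$ and $\cL$ are given by the exponential and logarithmic series of one another, which gives (L1) and (L3). For (L4), write $\theta=\theta_0/q$, where $q$ and the coefficients of $\theta_0$ lie in $R$. The two conditions say respectively that
$$q\,(u^n\cdot\theta_0)=(u^n\cdot q)\,\theta_0\quad\text{for all }n\ge0,
\qquad
q\,\cL^n\theta_0=(\cL^nq)\,\theta_0\quad\text{for all }n\ge0,$$
and the same two series show that these are equivalent.

In case (II) we view $K$ inside $\cM((y))$, where $\cM$ is the fraction field of $C^\omega(C)$. Orders and leading coefficients refer to the variable $y$. For vector fields they are computed in the frame $\partial_x,\ y\partial_y$. The group $G$ preserves orders, the order of a bracket is at least the sum of the orders, and $\log u$ has order at least $1$.

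\begin{proof}[Proof of Proposition~\ref{p:formal}]
If $U=1$, then $G''=1$. Otherwise let $A$ be the last nontrivial derived subgroup of $U$, and let $\fa$ be the real span of $\log A$. This is a nonzero $G$-invariant space of commuting vector fields.

Suppose first that $\fa$ contains two fields $\xi_1,\xi_2$ independent over $K$. A field $f_1\xi_1+f_2\xi_2$ commutes with both of them only if $f_1$ and $f_2$ are constant. So $\fa$ has dimension two and is its own centralizer. After passing to a finite index subgroup, the image of $G$ in $\GL(\fa)$ is metabelian. Then $G''\subset U$ acts trivially on $\fa$, so $\log G''\subset\fa$ by (L4). Hence $G''$ is abelian and $\lvir(G)\le3$.

We may thus assume that $\fa\subset K\xi$ for some nonzero $\xi\in\fa$. Let
$$K_0=\{f\in K:\xi f=0\}$$
be the field of first integrals. It is $G$-invariant. Since $\fa$ is abelian, we have $\fa\subset K_0\xi$. By (L3), the field $[\log u,\xi]$ is proportional to $\xi$ and commutes with $\xi$. So
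\begin{equation}\label{e:xi}
g\cdot\xi=c(g)\,\xi\ \text{ with }c(g)\in K_0^\times\quad(g\in G),
\qquad [\log u,\xi]\in K_0\,\xi\quad(u\in U).
\end{equation}
Let $\ft$ be the space of fields in $K\xi$ with coefficients in $R$. It is an $I$-adically closed Lie algebra, normalized by $\log U$. By (L1) and (L2),
$$U_\xi:=\{u\in U:\log u\in\ft\}$$
is a normal subgroup of $G$, and $\log(uv)\equiv\log u\pmod{\ft}$ for $u\in U$ and $v\in U_\xi$. The proposition follows from the next two claims.

\begin{claim}
We have $G''\subset U_\xi$.
\end{claim}

We may assume that $U\ne U_\xi$. Let $B/U_\xi$ be the last nontrivial derived subgroup of $U/U_\xi$. Then $B$ is normal in $G$. Fix $u\in B\setminus U_\xi$, put $\eta=\log u$, and define a $1$-form $\omega$ by
$$\omega(\xi)=0,\qquad\omega(\eta)=1.$$
It is closed, because $d\omega(\xi,\eta)=-\omega([\xi,\eta])=0$. By (L4) and Cartan's formula,
\begin{equation}\label{e:const}
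\omega(\log v)\in\R\qquad\text{for every }v\in U\text{ that fixes }\omega .
\end{equation}
For $v\in B$ we have $vuv^{-1}\in uU_\xi$, so $v\cdot\eta\equiv\eta\pmod\ft$ and $v$ fixes $\omega$. For $g\in G$, apply \eqref{e:const} to $v=gug^{-1}\in B$. We get $\omega(g\cdot\eta)\in\R$, while $\omega(g\cdot\xi)=0$. So $G$ preserves the line $\R\omega$, and $G'$ fixes $\omega$.

Next we show that $G'\subset U$ in case (II) as well. Write $\omega=P\,dx+Q\,dy/y$, and let $k$ be the minimum of the orders of $P$ and $Q$. As $\omega(\eta)=1$, we have $k\le-1$. Closedness gives $kP_k=Q_k'$ for the coefficients of $y^k$, so $Q_k\ne0$. For $g\in G'$, the coefficient of $y^k\,dy/y$ in the pullback $g^*\omega$ is $\lambda_g^kQ_k$. Hence $\lambda_g=1$, that is, $g\in U$.

In both cases, \eqref{e:const} now defines a map $t:G'\to\R$ by $t(v)=\omega(\log v)$. If $\omega$ is constant on two vector fields, then it vanishes on their bracket, since it is closed. So $t$ is a homomorphism by (L2). Therefore $G''\subset\ker t\subset U_\xi$.

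\begin{claim}
The group $U_\xi$ is metabelian, and in case (II) it is abelian.
\end{claim}

By (L4), $U_\xi$ fixes $K_0$ pointwise, so $c:U_\xi\to K_0^\times$ is a homomorphism. If $c(u)=1$, then $\log u$ commutes with $\xi$, so it lies in the abelian algebra $K_0\xi$. Thus the kernel is abelian and $U_\xi$ is metabelian.

In case (II) we show that $c$ is trivial on $U_\xi$. Suppose that $c(u)\ne1$, and write $\log u=f\xi$. Then
$$[\xi,\log u]=\phi\,\xi,\qquad\text{where }\phi=\xi f .$$
By \eqref{e:xi} and (L4), we have $\phi\in K_0^\times$. Its order $j$ is at least $1$, by the estimate for the order of a bracket. Write
$$\phi=\gamma(x)y^j+\cdots,\qquad \xi=y^k\bigl(\alpha(x)\partial_x+\beta(x)\,y\partial_y\bigr)+\cdots,$$
where $\gamma\in\cM^\times$, and $\alpha,\beta$ are analytic and not both zero. For $\psi=\psi_my^m+\cdots$ in $\cM((y))$, we have
\begin{equation}\label{e:lead}
\xi\psi=(\alpha\psi_m'+m\beta\psi_m)\,y^{m+k}+\cdots .
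\end{equation}
Taking $\psi=\phi$ shows that $\alpha\ne0$ and $\beta/\alpha=-\gamma'/(j\gamma)$. Consequently, whenever the displayed coefficient in \eqref{e:lead} vanishes, $\psi_m^j$ is a constant multiple of $\gamma^m$.

Apply this to the first integral $g\cdot\phi$, for $g\in G$. It has order $j$, and its leading coefficient is $\gamma\circ g^{-1}$ times a nowhere vanishing analytic function. So the finite set of zeros and poles of $\gamma$ is $G$-invariant, hence empty. Apply it next to $c(g)$, which has order $0$: its leading coefficient is a nonzero constant. The coefficient of $y^k\partial_x$ in $g\cdot\xi$ is $\alpha\circ g^{-1}$ times a nowhere vanishing analytic function. So by \eqref{e:xi} the zero set of $\alpha$ is also $G$-invariant, hence empty.

As $\gamma$ has no zeros or poles, $\pm\phi$ has a $j$-th root $\phi_1=|\gamma|^{1/j}y+\cdots$ in $\cM((y))$, and $\xi\phi_1=0$. The element $w=f/\phi$ satisfies $\xi w=1$, so its order $m$ is at most $-k$. If $m<-k$, then $w_m$ is a constant multiple of $|\gamma|^{m/j}$ by \eqref{e:lead}, and subtracting a multiple of $\phi_1^m$ raises the order of $w$. After finitely many steps we have $\xi w=1$ and $m=-k$. Now \eqref{e:lead} reads
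$$\bigl(|\gamma|^{k/j}\,w_{-k}\bigr)'=|\gamma|^{k/j}/\alpha .$$
The right side is analytic and nowhere zero. So $|\gamma|^{k/j}w_{-k}$ has no poles, and it is an analytic function on $C$ without critical points. This is impossible. The claim and the proposition follow.
\end{proof}

\subsection{The torus}

\begin{proposition}\label{p:torus}
Let $G\le\Diff^\omega_+(\T^2)$ be solvable with $d(G)=2$. Then $\lvir(G)\le2$.
\end{proposition}

Fix such a group and a $G$-invariant probability measure $\mu$. Let $G_0$ be the kernel of $G\to\SL_2(\Z)$. The mean rotation vector $\rho_\mu$ is additive on lifts of elements of $G_0$, so it induces a homomorphism $G_0\to\T^2$. Let $N$ be its kernel. (For nilpotent groups, Firmo and Rib\'on \cite{FR} use the vanishing of rotation vectors to find global fixed points.)

We have $G_0'\subset N$, and $N$ is normal in $G$ by \eqref{e:conj}. Each $a\in N$ has a unique lift $\tilde a$ with $\rho_\mu(\tilde a)=0$. The map $a\mapsto\tilde a$ is a homomorphism, compatible with conjugation by $G$. We write $\hat a$ for the homeomorphism of $\An$ induced by $\tilde a$.

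The group $N$ is torsion free. Indeed, an element $a\in N$ of finite order preserves a flat metric, and being isotopic to the identity, it is a translation for that metric. Its lift $\tilde a$ has finite order too, so it is the identity.

\begin{lemma}\label{l:circles}
Let $A\le N$ be a nontrivial abelian normal subgroup of $G$. Let $\cC_A$ be the set of connected components of the sets $\Fix(a)$, for $a\in A\setminus\{1\}$. Then $A$ has no finite orbit, and $\cC_A$ is a $G$-invariant family, possibly empty, of pairwise disjoint homotopically nontrivial circles.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:analytic}(3), $A$ has no finite orbit, so neither do its finite index subgroups. As $A$ preserves $\Fix(a)$, Lemma~\ref{l:analytic}(1) shows that each member of $\cC_A$ is a circle whose stabilizer in $A$ has finite index. Two distinct members meet in a finite set invariant under a finite index subgroup of $A$, so they are disjoint. The family is $G$-invariant because $A$ is normal.

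Suppose that $C\in\cC_A$ is null-homotopic, and let $A_1\le A$ be its stabilizer. Fix a closed lift $\tilde C\subset\R^2$. The lifts of elements of $A_1$ that preserve $\tilde C$ form a group isomorphic to $A_1$. By Theorem~\ref{t:FHP}(1), every finitely generated subgroup of $A_1$ has a fixed point in $\T^2$. By compactness so does $A_1$, a contradiction.
\end{proof}

\begin{lemma}\label{l:dev}
Suppose that $N\ne1$. After a change of coordinates in $\SL_2(\Z)$, and after replacing $G$ by a subgroup of index at most two containing $G_0$, the following holds. The group $G$ fixes the homology class $(1,0)$, and the oscillations of $\delta_h$ are bounded as $h$ ranges over all lifts to $\An$ of elements of $G$.
\end{lemma}

Note that if $g\in G$ fixes the class $(1,0)$, then $g_*$ is upper unitriangular, so $g$ lifts to $\An$ and its lifts are admissible.

\begin{proof}
Let $A$ be the last nontrivial derived subgroup of $N$, and fix $a\in A\setminus\{1\}$.

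Suppose first that $a$ has a periodic point. Then $\cC_A\ne\emptyset$, since $a$ has infinite order. Its members are disjoint, so we may choose coordinates in which they all have class $\pm(1,0)$. A subgroup of index at most two fixes this class. The lifts of the members of $\cC_A$ to $\An$ are pairwise disjoint essential circles. Fix one of them, $X$. Each of the others is a translate $\sigma^kX$ or lies between two consecutive translates, so their heights are bounded. Lemma~\ref{l:osc} concludes the proof in this case.

Suppose now that $a$ has no periodic point. We have $0\in\Rot(\tilde a)$. By Theorem~\ref{t:rot}(1), $\Rot(\tilde a)$ is a nondegenerate segment with $0$ in its relative interior. By Theorem~\ref{t:rot}(2), we may choose coordinates in which it is horizontal. By Theorem~\ref{t:rot}(3), the powers of $\hat a$ have uniformly bounded vertical displacements. So $\hat a$ preserves a circloid $X$.

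For $b\in A$, the circloid $\hat bX$ is $\hat a$-invariant, because $\hat a$ and $\hat b$ commute. By Lemmas~\ref{l:height} and~\ref{l:osc}, the functions $\delta_{\hat b}$ have bounded oscillations. They have mean zero for $\mu$, so they are uniformly bounded. This has two consequences.

First, $\Rot(\tilde b)\subset\R\times\{0\}$ for all $b\in A$. Taking $b=gag^{-1}$ and using \eqref{e:conj}, we see that $g_*$ preserves the horizontal line for every $g\in G$. So a subgroup of index at most two fixes $(1,0)$, and we replace $G$ by it.

Second, the group $\hat A=\{\hat b:b\in A\}$ preserves a circloid $X'$. Every lift $h$ of an element of $G$ normalizes $\hat A$, so $hX'$ is $\hat a$-invariant. A second application of Lemmas~\ref{l:height} and~\ref{l:osc} concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:torus}]
If $N=1$, then $G_0$ is abelian. Solvable subgroups of $\SL_2(\Z)$ are virtually cyclic, so $G$ is virtually metabelian.

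Suppose that $N\ne1$, and apply Lemma~\ref{l:dev}. Let $\hat G$ be the group of all lifts of elements of $G$ to $\An$. The formula
$$\tau(h)=\int\delta_h\,d\mu$$
defines a homomorphism $\hat G\to\R$ with $\tau(\sigma)=1$. By Lemma~\ref{l:dev}, its kernel $\hat H$ has uniformly bounded vertical displacements. This kernel projects isomorphically onto a normal subgroup $H$ of $G$, and $G/H$ embeds in $\R/\Z$. Put $H_0=H\cap G_0$. Then $G/H_0$ embeds in $\R/\Z\times\Z$, so it suffices to prove that $H_0$ is abelian.

Suppose that it is not, and let $A$ be its last nontrivial derived subgroup. Then $A$ is an abelian normal subgroup of $G$, and
$$A\subset H_0'\subset N .$$
So Lemma~\ref{l:circles} applies to $A$. The lifts $\hat a$, for $a\in A$, form a subgroup $\hat A$ of the derived subgroup of $\hat H$.

\begin{claim}\label{cl:fix}
Every element of $\hat A$ has a fixed point on every $\hat H$-invariant circloid $\Lambda$.
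\end{claim}

Let $\nu$ be an $\hat H$-invariant probability measure on $\Lambda$. The mean horizontal displacement with respect to $\nu$ is a homomorphism $\hat H\to\R/\Z$, so it vanishes on $\hat A$. The claim follows from Theorem~\ref{t:Ko}.

\smallskip
Since $\hat H$ does preserve a circloid, $\cC_A$ is nonempty. Its members have class $\pm(1,0)$. Otherwise the preimage in $\An$ of one of them would be a finite union of properly embedded lines. A finite index subgroup of $\hat A$ would preserve one of these lines and its orientation, with bounded orbits. It would then fix the supremum of an orbit, which is impossible because $A$ has no finite orbit.

The lifts to $\An$ of the members of $\cC_A$ therefore form a $\hat G$-invariant family $\hat\cC$ of pairwise disjoint essential circles. It is totally ordered by setting $E<E'$ when $E\subset U^-(E')$.

\begin{claim}\label{cl:inv}
Some circle of $\hat\cC$ is $\hat H$-invariant.
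\end{claim}

Fix $E_0\in\hat\cC$ and put
$$\Omega=\bigcup_{h\in\hat H}U^-(hE_0).$$
This is an $\hat H$-invariant connected open neighborhood of the lower end, and $y$ is bounded above on it. So $\Lambda=\Lambda(\Omega)$ is an $\hat H$-invariant circloid. By Claim~\ref{cl:fix}, at least one circle of $\hat\cC$ meets $\Lambda$.

Let $E$ be any such circle. By \eqref{e:Lambda} it is not contained in $\Omega$, so $E\ge hE_0$ for all $h\in\hat H$. This means that $\Omega\subset U^-(E)$. By \eqref{e:Lambda} again, $\Lambda$ does not meet $U^+(E)$, so it meets no circle $E'>E$. It follows that exactly one circle of $\hat\cC$ meets $\Lambda$. This circle is $\hat H$-invariant, which proves the claim.

\smallskip
By Claim~\ref{cl:inv}, some $C\in\cC_A$ is $H$-invariant. As $H$ is normal, it preserves every circle $gC$ with $g\in G$. There are infinitely many of these circles, since $d(G)=2$. On each of them, $H_0$ preserves the orientation, because it acts trivially on homology. It has no finite orbit, because it contains $A$. By Lemma~\ref{l:circle}, $H_0'$ fixes all the circles $gC$ pointwise. But for $a\in A\setminus\{1\}$, the set $\Fix(a)$ is a finite union of circles. This contradiction shows that $H_0$ is abelian.
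\end{proof}

\subsection{Proof of Theorem~\ref{t:main} and its corollaries}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Suppose that $S$ is not orientable. The lifts of the elements of $G$ to the orientation cover form a group $G_+\times\Z/2$, where $G_+\cong G$ consists of the orientation preserving lifts. The invariant submanifolds of $G_+\times\Z/2$ are the preimages of those of $G$. So $d(G_+)=d(G)$ by Lemma~\ref{l:analytic}(2). By the same lemma, we may therefore assume in all cases that $S$ is oriented and $G\le\Diff^\omega_+(S)$.

If $d(G)=0$, a finite index subgroup fixes a point, and Proposition~\ref{p:formal}(I) applies. If $d(G)=1$, a finite index subgroup preserves a circle and has no finite orbit, and Proposition~\ref{p:formal}(II) applies. If $d(G)=2$, then $S$ is a torus by Proposition~\ref{p:chi}, and Proposition~\ref{p:torus} applies.
\end{proof}

Corollary~\ref{c:four} follows at once.

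\begin{proof}[Proof of Corollary~\ref{c:thompson}]
The group $W_n$ has derived length $n$. For every $k\geq1$, the $k$-th powers of its $n$ standard generators generate a copy of $W_n$. So $\lvir(W_n)=n$, and $W_5$ does not embed in $\Diff^\omega(S)$ by Corollary~\ref{c:four}.

The group $F$ contains a copy of itself supported in a fundamental interval of one of its elements. So it contains $F\wr\Z$, and hence every $W_n$. The remaining statements follow because every proper quotient of $F$ is abelian, and $T$ is simple and contains $F$ \cite{CFP}.
\end{proof}

\section{Solvable groups with large virtual derived length}

\subsection{An example on every surface}

\begin{proof}[Proof of Theorem~\ref{t:opt}(1)]
On the round sphere $X^2+Y^2+Z^2=1$, put
$$s=X^2+Y^2,\qquad \Theta=X\partial_Y-Y\partial_X,\qquad V=\tfrac14\operatorname{grad}s .$$
The field $V$ is tangent to the meridians, and $Vs=s(1-s)$. Consider the four analytic vector fields
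$$\frac{\sin^2\pi s}{\pi s(1-s)}\,V,\qquad
-\frac{\sin\pi s\cos\pi s}{\pi s(1-s)}\,V,\qquad XY\,\Theta,\qquad X^2\,\Theta ,$$
and let $\Gamma$ be the group generated by their time-one maps.

The functions $t=-\cot\pi s$ and $m=Y/X$ identify the open set $\{X>0,\ Z>0\}$ with $\R^2$. In these coordinates the four fields are
$$\partial_t,\qquad t\,\partial_t,\qquad s(t)\,m\,\partial_m,\qquad s(t)\,\partial_m .$$
They are complete on $\R^2$, so $\Gamma$ preserves this open set. It acts on it faithfully, by maps of the form
$$(t,m)\mapsto\bigl(\lambda t+b,\ e^{\alpha(t)}m+\beta(t)\bigr).$$
Hence $\Gamma^{(4)}=1$.

Let $L\le\Gamma$ have finite index. Write $M_\alpha(t,m)=(t,e^{\alpha(t)}m)$ and $B_\beta(t,m)=(t,m+\beta(t))$. For some $n\geq1$, the group $L$ contains the translation $t\mapsto t+n$, the dilation $t\mapsto e^nt$, and the maps $M_{ns}$ and $B_{ns}$. So both $L$ and $L'$ contain a nontrivial translation in $t$.

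The commutator of the translation by $b\neq0$ with $M_\alpha$ is $M_{\alpha(\cdot-b)-\alpha}$, and likewise for $B_\beta$. If a nonzero function tends to $0$ at $-\infty$, as $s(t)$ does, then such a difference is again nonzero and tends to $0$ at $-\infty$. Applying this twice, we find $M_\alpha,B_\beta\in L''$ with $\alpha$ and $\beta$ analytic and nonzero. Their commutator is $B_{(e^\alpha-1)\beta}\ne1$. So $L^{(3)}\ne1$, and $\lvir(\Gamma)=4$.

The four fields are invariant under the antipodal map, so $\Gamma$ acts faithfully on $\RP^2$. It fixes the point $[0:0:1]$, and its differentials there are scalar. The action lifts to the real blow-up of this point and fixes the exceptional circle pointwise.

At a fixed point on an invariant circle, the tangent line to the circle is invariant. Blowing up such a point therefore produces a fixed point on the new exceptional circle. By induction, $\Gamma$ acts faithfully and analytically on the connected sum of $k$ projective planes for every $k\ge1$. It then acts on the orientation cover of that surface, which has genus $k-1$. Diffeomorphic closed analytic surfaces are analytically diffeomorphic \cite{Gr}, so this covers every $S$.
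\end{proof}

\subsection{Groups without finite orbits}

\begin{proof}[Proof of Theorem~\ref{t:opt}(2)]
For $d=0$, use part (1) and Corollary~\ref{c:four}.

For $d=1$, let $G$ consist of the maps of the torus $\R/\Z\times\RP^1$ given by
$$(x,m)\mapsto\bigl(x+b,\ e^{\alpha(x)}m+\beta(x)\bigr),\qquad b\in\R/\Z,\quad\alpha,\beta\in C^\omega(\R/\Z).$$
This solvable group has no finite orbit and preserves the circle $m=\infty$. It is generated by one-parameter subgroups, so it has no proper subgroup of finite index. As above, $G'$ contains noncommuting maps $M_\alpha$ and $B_\beta$, while $G''$ is abelian. So $\lvir(G)=3$.

For $d=2$, let $G$ be generated by the translations of $\T^2$ and a hyperbolic matrix in $\SL_2(\Z)$. It is metabelian and transitive. Each finite index subgroup contains all translations and a nontrivial power of the matrix, so $\lvir(G)=2$.
\end{proof}

\end{document}
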